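\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Quest}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Example}[Th]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\simq}{\sim_{\QQ}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}

\title{Which rationally connected threefolds are birational to varieties of Fano type?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Threefolds of Fano type are birationally unbounded, yet they do not exhaust the rationally connected threefolds. We classify them birationally, apart from one bounded family. There are two series: conic bundles with a rational bisection, and pencils of log del Pezzo surfaces carrying an ample log canonical curve which satisfies an explicit condition. We also decide, outside a bounded family, when a del Pezzo fibration of degree $1$, or a pencil of divisorially canonical Fano varieties of any dimension, is birational to a variety of Fano type.
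\end{abstract}

\section{Introduction}

A normal projective variety $X$ is of \emph{Fano type} if $-(K_X+B)$ is ample for some klt pair $(X,B)$. Such varieties are rationally connected, and on them the minimal model program (MMP) works for every divisor. Cascini and Gongyo asked whether they occur in every rationally connected birational class \cite[Question~5.2]{CG}. Krylov \cite{Kr} showed that they do not, using a del Pezzo fibration of degree $1$ and pencils of double spaces. Koll\'ar \cite{Ko17} then studied conic bundles and related the problem to their bisections. This leaves the question which motivates \cite{Kr}.

\begin{Quest}\label{Q}
Which birational classes contain a variety of Fano type?
\end{Quest}

If the singularities of $(X,B)$ are bounded, then so is $X$ \cite{Ji,B21}. Without this restriction there are infinitely many families even up to birational equivalence, by Lin \cite{Lin} in dimension $3$ and Okada \cite{Ok} in higher dimensions. The main result of this paper describes everything that is unbounded in dimension $3$.

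Put $\KK=\CC(t)$. A \emph{model} of a $\KK$-variety $F$ is a normal projective complex variety with a morphism to $\PP^1$ whose generic fiber is birational to $F$. We write $\Phi$ for the class of a fiber.

A \emph{cone pair} $(F,E)$ consists of a geometrically integral klt projective surface $F$ over $\KK$ and an ample prime divisor $E$ such that $(F,E)$ is log canonical (lc) and $-(K_F+E)\equiv rE$ with $r\geqslant0$. The name reflects that $F\setminus E$ is a deformation of negative weight of a cone over $E$, as in \cite{Pi}. The \emph{link} of $(F,E)$ is the normalization $Z$ of $E$ together with the different
\[
B=\sum\Big(1-\frac1{m_i}\Big)p_i,\qquad m_i\in\{2,3,\dots,\infty\}.
\]
We call $m_i$ the index of the closed point $p_i$.

\begin{Def}\label{Adm}
A link is \emph{admissible} if one of the following holds.
\begin{enumerate}[(a)]
\item $Z$ has genus one and its models are birationally ruled.
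\item Some $p_i$ has index $\infty$, and its residue field is the function field of a rational curve.
\item $Z=\PP^1_\KK$ and $B$ is supported on at most three $\KK$-points.
\item $Z=\PP^1_\KK$, and $B$ is supported on a point of degree $2$ and finite index $m$ and on at most one $\KK$-point. The point of degree $2$ defines a double cover of $\PP^1$ with $2k$ branch points, and $\frac1m+\frac1k>\frac12$.
\item $Z=\PP^1_\KK$ and $B=(1-\frac1m)C$, where either $C$ is a point of degree $d=3$ and $m\in\{2,3\}$, or $C$ is reduced of degree $d=4$ and $m=2$. On some model $\FF_n$ of $Z$, with minimal section $\sigma$, the closure of $C$ has class $d\sigma+b\Phi$ with $(1-\frac1m)b<n+2$.
\end{enumerate}
\end{Def}

\begin{Th}\label{MainTh}
There is a birationally bounded set $\mathfrak B$ of threefolds of Fano type with the following property. A complex threefold is birational to a variety of Fano type if and only if it is birational to a member of $\mathfrak B$ or to one of the following:
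\begin{enumerate}[(A)]
\item a conic bundle over a rational surface with a bisection which is a rational surface, that is, $u^2-a(x,y)v^2=b(x,y)$, where $b\neq0$ and $z^2=a(x,y)$ is a rational surface;
\item a model of $F$, where $(F,E)$ is a cone pair with admissible link.
\end{enumerate}
\end{Th}

In both series only a part of the equation is constrained. In (A) the function $b$ is arbitrary. A typical member of (B) is $w^2=z^3+x^5+\cdots$, where the dots are monomials of lower weight whose coefficients are polynomials in $t$ of any degree. The link sees only the leading form.

For the two kinds of fibrations used in \cite{Kr}, the criterion can be read off from the given fibration. Following Pukhlikov \cite{Pu}, we call a terminal Fano variety $F$ with $\operatorname{Cl}(F)=\mathbb Z K_F$ \emph{divisorially canonical} if $(F,D)$ is canonical for every effective $D\simq-K_F$. The double spaces of \cite[Theorem~3.3]{Kr} are examples.

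\begin{Th}\label{RigTh}
For each $n\geqslant3$ there is a birationally bounded set $\mathfrak B_n$ with the following property. Let $X\to\PP^1$ be an $n$-dimensional Mori fiber space which is not birational to a member of $\mathfrak B_n$. Suppose that its generic fiber $F$ is divisorially canonical or is a del Pezzo surface of degree $1$. Then $X$ is birational to a variety of Fano type if and only if there is $E\in|-K_F|$, defined over $\KK$, such that
\begin{enumerate}[(i)]
\item $E$ has canonical singularities and its models are uniruled, or
\item $E$ is a nodal curve and the field of definition of a branch at the node is the function field of a rational curve, or
\item $E$ is a cuspidal curve.
\end{enumerate}
If there is no such $E$, then every birational map from $X$ to a Mori fiber space is defined over $\PP^1$ and is an isomorphism on generic fibers.
\end{Th}

The proofs rest on the notion of a \emph{positive complement} of a variety over $\KK$. This is a Calabi--Yau boundary which extends to an effective divisor $D$ with $K+D\simq-\lambda\Phi$ and $\lambda>0$. In Section~\ref{SPos} we show that a positive complement produces a model of Fano type, and that positivity can be checked on a single lc stratum. In Section~\ref{SEx} we construct the two series, and we show that a positive complement which is not klt always leads to one of them.

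The main work is in Section~\ref{SBd}, where we bound the remaining threefolds. We use Birkar's theorems on complements and on Fano varieties \cite{B19,B21}. The known results on Fano type fibrations \cite{Ji,B22} require $\varepsilon$-lc pairs, and we have no such bound. Instead we show that some lc place of a bounded complement is a big divisor, and that the horizontal lc curves are irrational. These curves therefore avoid the base locus of the mobile part of that divisor, and the cone theorem provides a bounded polarization. The volume estimates follow the method of \cite{Ji}.

\section{Preliminaries}

Varieties are normal and projective, over $\CC$ or over $\KK$. Divisors have rational coefficients. Mori fiber spaces are terminal and $\QQ$-factorial. A pair is $\varepsilon$-lc if all its log discrepancies are at least $\varepsilon$.

A \emph{complement} of $X$ is an effective divisor $\Delta$ such that $(X,\Delta)$ is lc and $K_X+\Delta\simq0$. It is an \emph{$N$-complement} if $N(K_X+\Delta)\sim0$. We keep the same letter for the crepant transform of a complement on another birational model.

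\begin{Lemma}\label{FT}
A variety is of Fano type if and only if it has a big klt complement. Let $X$ be of Fano type.
\begin{enumerate}[(i)]
\item A $\QQ$-factorial terminalization of $X$ is of Fano type. If $X$ is $\QQ$-factorial, then it is a Mori dream space. Contractions and steps of any MMP preserve the Fano type property.
\item Finitely many exceptional divisors of log discrepancy $<1$ with respect to a complement can be extracted on a $\QQ$-factorial variety of Fano type.
\item Let $X$ be $\QQ$-factorial, and let $X\to T$ be a contraction onto a $\QQ$-factorial variety of Picard rank one. After a birational contraction over $T$ which does not change the generic fiber, every vertical prime divisor is a positive multiple of the pullback of an ample divisor.
\item Let $X$ be a $\QQ$-factorial threefold and let $P$ be a mobile divisor. Then every curve in the stable base locus of $P$ is rational.
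\end{enumerate}
\end{Lemma}
\begin{proof}
For the first claim and (i) see \cite[\S2]{PS} and \cite{BCHM}. For (ii), move the complement slightly towards a big klt one and apply \cite[Corollary~1.4.3]{BCHM}.

For (iii), let $V$ be a vertical prime divisor which has image of codimension $\geqslant2$, or which is not the only divisor dominating its image. The $V$-MMP over $T$ contracts $V$ by \cite[Lemma~3.3]{B12}. We repeat this as long as possible.

In (iv) the $P$-MMP consists of flips and makes $P$ semiample. So a curve in the stable base locus becomes a flipping curve at some step, and flipping curves are rational.
\end{proof}

\begin{Th}[{\cite[Theorem~1.7]{B19}, \cite[Theorem~1.1, Corollary~1.2]{B21}}]\label{Birkar}
Fix $n$ and $\varepsilon>0$.
\begin{enumerate}[(i)]
\item There is $N=N(n)$ such that every $n$-fold of Fano type has an $N$-complement.
\item The $n$-folds which have a big $\varepsilon$-lc complement, or which are $\varepsilon$-lc weak Fano varieties, form a bounded family.
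\end{enumerate}
\end{Th}

Part (i) reduces to the case of nef $-K_X$ by running the $(-K_X)$-MMP. From now on $N$ denotes this number.

\begin{Th}[Canonical bundle formula, {\cite{Am,Ko07}}]\label{CBF}
Let $\pi\colon X\to T$ be a contraction onto a $\QQ$-factorial variety. Let $D\geqslant0$ satisfy $K_X+D\simq\pi^*A$, and let $(X,D)$ be lc over the generic point of $T$. Then $A-K_T$ is pseudoeffective.
\end{Th}

In particular, a birationally ruled surface with a complement has irregularity at most $1$. We use adjunction and its inversion in the form of \cite[Chapter~4]{Ko13}.

\begin{Lemma}\label{NonUni}
Let $\pi\colon X\to T$ be as in the conclusion of Lemma~\ref{FT}(iii). Suppose that the horizontal part of an $N$-complement $\Delta$ is a prime divisor $\cE$ which is not uniruled. Then $X$ is birational to a $\frac1N$-lc weak Fano variety.
\end{Lemma}
\begin{proof}
Write $\Delta-\cE\simq s\pi^*H$ with $H$ ample and $s\geqslant0$. On the normalization of $\cE$ we have $K_{\cE^\nu}+\Diff(0)\simq-s\pi^*H$. The canonical class of a resolution of $\cE$ is pseudoeffective \cite{BDPP}. Hence $s=0$, the different vanishes, and $\cE^\nu$ is canonical.

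So $\Delta=\cE$ and $(X,\cE)$ is plt. Thus every divisor other than $\cE$ has log discrepancy at least $\frac1N$. The $(-K_X)$-MMP is crepant for this pair, and it does not contract the big divisor $\cE$. Its result is the required variety.
\end{proof}

\section{Positive complements}\label{SPos}

\begin{Def}
A complement $\Delta$ of a $\KK$-variety $F$ is \emph{positive} if there are a model $S$ and an effective divisor $D$ on $S$ such that $K_S+D\simq-\lambda\Phi$ with $\lambda>0$, and the generic fiber of $(S,D)$ is crepant birational to $(F,\Delta)$.
\end{Def}

If $X\to\PP^1$ is a contraction and $X$ is of Fano type, then there is a klt pair $(X,\Delta_0)$ with
\begin{equation}\label{Delta0}
K_X+\Delta_0\simq-\lambda\Phi,\qquad\lambda>0,
\end{equation}
because ampleness is an open condition. So the generic fiber has a positive complement. The next proposition is a converse. Its hypothesis holds for every positive complement, as one sees on a resolution of $S$.

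\begin{Prop}\label{Model}
Let $F$ be a geometrically integral variety of Fano type over $\KK$ with a complement $\Delta$. Let $W$ be a smooth model whose generic fiber $W_\KK$ has a birational morphism to $F$. Suppose that the crepant pullback of $\Delta$ extends to a divisor $\Delta_W$ such that
\begin{enumerate}[(i)]
\item $K_W+\Delta_W\simq-\lambda\Phi$ with $\lambda>0$;
\item every fiber has a component whose coefficient in $\Delta_W$ is nonnegative.
\end{enumerate}
Then $\Delta$ is positive, and this is realized by an lc pair $(Y,\Delta_Y)$ with $Y$ $\QQ$-factorial and of Fano type. If $(F,\Delta)$ is $\varepsilon$-lc, then $Y$ can be chosen in a bounded family depending only on $\varepsilon$ and $\dim F$.
\end{Prop}
\begin{proof}
Let $\Gamma$ be a klt complement of $F$. Extend its crepant pullback to a divisor $\Gamma_W$ with $K_W+\Gamma_W\simq0$. Let $R$ be the closure of the reduced exceptional divisor of $W_\KK\to F$. After blowing up, $R$ and the horizontal parts of $\Delta_W$ and $\Gamma_W$ have simple normal crossings (snc).

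Subtract nonnegative multiples of fibers from $\Delta_W$, so that all vertical coefficients become $\leqslant0$ and each fiber has a component of coefficient $0$. This does not decrease $\lambda$. All log discrepancies of $(W,\Delta_W)$ are now nonnegative.

Next add multiples of fibers to $\Gamma_W$ so that, in each fiber, its largest coefficient along the components of $\Delta_W$-coefficient $0$ equals $0$. Put
\[
\Theta=(1-\eta)\Delta_W+\eta\Gamma_W,\qquad 0<\eta\ll1.
\]
If $(F,\Delta)$ is $\varepsilon$-lc, take $\eta=0$ instead. Then $K_W+\Theta\simq-\lambda'\Phi$ with $\lambda'>0$. The horizontal coefficients of $\Theta$ are at most $1-\varepsilon$, where $\varepsilon\in(0,1]$ is the given number in the second case. The vertical coefficients are $\leqslant0$. Each fiber has a component of $\Theta$-coefficient $0$, and every such component has $\Delta_W$-coefficient $0$.

Write $\Theta=\Theta^+-\Theta^-$ and set $B=\Theta^++\frac\varepsilon2R$ and $G=\Theta^-+\frac\varepsilon2R$. The pair $(W,B)$ is $\frac\varepsilon2$-lc, the divisor $B$ is big over $\PP^1$, and
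\[
K_W+B\simq G-\lambda'\Phi .
\]
By \cite{BCHM} there is a minimal model $(Y,B_Y)$ over $\PP^1$. Only components of $G$ are contracted, and $G_Y$ is semiample over $\PP^1$. The restriction of $G$ to $W_\KK$ is exceptional over $F$, so $G_Y$ is vertical. Being relatively nef, it is a combination of whole fibers. But each fiber has a component outside $G$. Therefore $G_Y=0$.

It follows that $-K_Y\simq B_Y+\lambda'\Phi$. This divisor is big, since $B_Y$ is effective and big over $\PP^1$. Adding general fibers with small coefficients to $B_Y$, we get a big $\frac\varepsilon2$-lc complement. Thus $Y$ is of Fano type, and boundedness follows from Theorem~\ref{Birkar}. All components of $\Delta_W$ with negative coefficient have been contracted. Hence its pushforward $\Delta_Y$ is effective, and $(Y,\Delta_Y)$ is crepant to $(W,\Delta_W)$ and lc.
\end{proof}

\begin{Lemma}\label{Lift}
Let $F$ be a geometrically integral variety of Fano type over $\KK$ with a complement $\Delta$. Let $Z$ be the normalization of a component of $\lfloor\Delta\rfloor$, with $\Delta_Z$ the different. If $\dim F=2$, we also allow $Z$ to be a node of $\lfloor\Delta\rfloor$ at which the pair is snc, with $\Delta_Z=0$. If $\Delta_Z$ is positive, then so is $\Delta$.
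\end{Lemma}
\begin{proof}
Let $(S,D)$ realize the positivity of $\Delta_Z$. Choose a smooth model $W$ and an extension $\Delta_W$ of the crepant pullback of $\Delta$ with $K_W+\Delta_W\simq0$. We may assume that the union of $\Delta_W$ with any fiber has snc support, and that the stratum $\cZ\subset W$ corresponding to $Z$ has a birational morphism to $S$.

Let $\Delta_\cZ$ be the divisor on $\cZ$ given by adjunction, and let $D_\cZ$ be the crepant pullback of $D$. Their difference is vertical and $\QQ$-linearly equivalent to a negative multiple of $\Phi$. So $D_\cZ=\Delta_\cZ+g^*A$, where $g\colon\cZ\to C$ is the Stein factorization over $\PP^1$ and $A=\sum a_qq$ has negative degree.

For $p\in\PP^1$ let $d_p$ be the minimum of $a_q/e_q$ over the points $q\in C$ above $p$, where $e_q$ is the ramification index. Then
\[
\sum_p d_p\leqslant\frac{\deg A}{\deg(C/\PP^1)}<0 .
\]
Hence $\Delta_W+\sum d_p\Phi_p$ satisfies condition (i) of Proposition~\ref{Model}.

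Over a point $q$ where the minimum is attained, the divisor which it induces on $\cZ$ coincides with $D_\cZ$. So this divisor has a nonnegative coefficient along some component of $g^{-1}(q)$. By the snc condition, that component is cut out by a component of $\Phi_p$ with the same coefficient. This is condition (ii).
\end{proof}

Note that a closed point has a positive complement if its residue field is the function field of a rational curve.

\begin{Lemma}\label{Uni}
Let $Z$ be geometrically integral over $\KK$, with canonical singularities and $K_Z\simq0$. The complement $0$ is positive if and only if the models of $Z$ are uniruled.
\end{Lemma}
\begin{proof}
If $K_S+D\simq-\lambda\Phi$ with $D\geqslant0$ and $\lambda>0$, then $S$ is uniruled \cite{BDPP}. Conversely, a smooth model has a good minimal model $S$ over $\PP^1$, because its generic fiber has one \cite[Theorem~2.12]{HX}. Then $K_S\simq c\Phi$, and $c<0$ if $S$ is uniruled.
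\end{proof}

\section{The two series in dimension 3}\label{SEx}

We say that a threefold is of type (A) or (B) if it is birational to a variety of the corresponding series in Theorem~\ref{MainTh}.

\begin{Lemma}\label{Links}
A link $(Z,B)$ is admissible if and only if $Z$ has a positive complement $\Gamma\geqslant B$.
\end{Lemma}
\begin{proof}
If $Z$ has genus one, then $B=0$ and we apply Lemma~\ref{Uni}.

Suppose that $B$ has a point $p$ of index $\infty$. If $(S,D)$ realizes the positivity of $\Gamma$, then the closure of $p$ has coefficient $1$ in $D$ and is rational by adjunction. Conversely, suppose that this curve is rational. Then the field of constants of $Z$ is a rational function field. Lemma~\ref{Lift}, applied over that field, shows that every complement $\Gamma\geqslant B$ is positive.

Otherwise $E$ is normal and geometrically connected, so $Z=\PP^1_\KK$ by Tsen's theorem. Since $\deg B\leqslant2$, the support of $B$ has one of the shapes listed in (c), (d), (e). In case (c) the pair is defined over $\CC$, and we use $\PP^1\times\PP^1$.

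In the other two cases put $c=1-\frac1m$. Passing to the minimal resolution of $S$ and contracting curves in fibers keeps $D$ effective. So positivity can always be realized on some $\FF_n$, where $-K=2\sigma+(n+2)\Phi$. In case (e) this forces $cb<n+2$. Conversely, if $cb<n+2$, we take $D=c\bar C+(2-cd)\sigma$.

In case (d) let $\bar C\sim2\sigma+b\Phi$ be the closure of the point of degree $2$. We have $b\geqslant2n$, and $b-n-1=p_a(\bar C)\geqslant k-1$. Thus positivity gives
\[
n+2>cb\geqslant(2c-1)(n+k)+(1-c)2n=n+(2c-1)k,
\]
which is the inequality $\frac1m+\frac1k>\frac12$.

Conversely, choose a coordinate $x$ in which the point of degree $2$ is $x^2=a(t)$ with $a$ squarefree, and the $\KK$-point of $B$, if there is one, is $x=\infty$. On $\FF_k$ the divisor $D=c\bar C+(2-2c)\sigma$ satisfies $K+D\simq((2c-1)k-2)\Phi$. Its restriction to $Z$ is a complement containing $B$.
\end{proof}

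\begin{Prop}\label{Suff}
Threefolds of types (A) and (B) are birational to varieties of Fano type.
\end{Prop}
\begin{proof}
(A) The covering involution $\iota$ of the rational surface $z^2=a$ is of Bertini, Geiser or de Jonqui\`eres type \cite{BB}. So it is biregular on a klt del Pezzo surface $S$. In the last case we may take $S=\{y_1y_2=h(x_0,x_1)\}\subset\PP(1,1,k,k)$, with $h$ squarefree and $\iota$ exchanging $y_1$ and $y_2$.

After multiplying $b$ by a square, we regard it as an invariant section of $L^2$, where the line bundle $L$ is pulled back from $S/\iota$. Let $\pi\colon Y\to S$ be the conic bundle $u_1u_2=bw^2$, where $u_1,u_2$ take values in $L$. The divisor $\Sigma=\{w=0\}$ is $\pi$-ample, and $d\log(u_1/w)$ generates $\omega_{Y/S}(\Sigma)$. Hence $(Y,\Sigma)$ is crepant birational to $\PP(\mathcal O\oplus L)$ with its two disjoint sections, and it is plt.

For small $\eta>0$ the pair $(Y,(1-\eta)\Sigma)$ is klt, and
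\[
-(K_Y+(1-\eta)\Sigma)\simq\eta\Sigma-\pi^*K_S
\]
is ample. Lift $\iota$ to $Y$ by exchanging $u_1$ and $u_2$. The quotient is of Fano type. It is birational to $u^2-av^2=b$ through $u_{1,2}=u\pm zv$.

(B) Let $\Gamma\geqslant B$ be a positive complement of the link. We extend it to a complement $\Delta\geqslant E$ of $F$. If $r=0$, take $\Delta=E$.

If $r>0$, then $L=-(K_F+E)$ is ample. By adjunction, $E$ is geometrically a smooth rational curve, or two such curves meeting at a node which lies outside $\Gamma-B$. A line bundle on $E$ is therefore determined by its degree. So for large and divisible $m$ the divisor $m(\Gamma-B)$ is cut out by a section of $mL|_E$, and this section lifts to $F$. Let $D$ be the divisor of a general lift. Then $\Delta=E+\frac1mD$ is a complement, by inversion of adjunction near $E$ and by Bertini's theorem elsewhere.

Now $\Delta$ is positive by Lemma~\ref{Lift}, and we apply Proposition~\ref{Model}.
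\end{proof}

\begin{Example}\label{Exs}
In each example $E$ is the curve at infinity and $r=1$.
\begin{enumerate}[(i)]
\item Take a smooth affine surface $w^2=z^3+\alpha(x)z+\beta(x)$ over $\KK$, with $\deg\alpha\leqslant3$ and $\deg\beta=5$, and close it up in $\PP(1,6,10,15)$. The link is a line with three $\KK$-points of indices $2,3,5$, so it is admissible.
\item Take $u^2-a(t)v^2=b(x)$ in $\PP(1,1,m,m)$, where $b\in\KK[x]$ is squarefree of degree $2m\geqslant4$ and $a$ is squarefree of degree $2k>0$. The link has two conjugate points of index $m$. It is admissible exactly when $(m-2)(k-2)<4$.
\item Take a smooth affine surface $u^2=y^3+a(t)x^4+\cdots$, with terms of lower weight omitted, and close it up in $\PP(1,3,4,6)$. For squarefree $a$, the link is admissible exactly when $\deg a\leqslant10$.
\end{enumerate}
\end{Example}

Call a conic bundle over a rational surface \emph{special} if it has a rational section, or a bisection which is birationally ruled with irregularity at most $1$.

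\begin{Lemma}\label{Special}
A special conic bundle is of type (A) or (B).
\end{Lemma}
\begin{proof}
Rational threefolds are of type (A). So we may assume that the bisection is ruled over an elliptic curve. The covering involution preserves the ruling. It acts on the elliptic curve with quotient $\PP^1$, since the base of the conic bundle is rational.

Hence the base has function field $\KK(x)$, and the bisection is obtained by adjoining $\sqrt{a(t)}$ with $\deg a=4$. The conic bundle is birational to $u^2-a(t)v^2=b(x)$. After a change of the coordinate $x$, the polynomial $b$ is squarefree of even degree $2m$. If $m\leqslant1$, the threefold is rational. Otherwise we use Example~\ref{Exs}(ii) with $k=2$.
\end{proof}

\begin{Prop}\label{NonKlt}
Let $F$ be a geometrically integral surface of Fano type over $\KK$ with a positive complement which is not klt. Then the models of $F$ are of type (A) or (B).
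\end{Prop}
\begin{proof}
Take $(Y,\Delta_Y)$ from Proposition~\ref{Model}. By Lemma~\ref{FT}(ii) we may assume that $\lfloor\Delta_Y\rfloor$ has a horizontal component $\cE$. Run the $(-\cE)$-MMP over $\PP^1$. It does not contract $\cE$, and it ends with a fibration $Y'\to T$ of relative Picard rank one on which $\cE$ is relatively ample. Adjunction gives an lc pair $(\cE^\nu,D)$ with $K_{\cE^\nu}+D\simq-\lambda\Phi$.

If $T=\PP^1$, then the generic fiber of $(Y',\cE)$ is a cone pair. Its link is admissible by Lemma~\ref{Links}. If $T$ is a surface, then $\cE$ is a section or a bisection of a conic bundle. It is birationally ruled and $\cE^\nu$ has a complement, so this conic bundle is special.
\end{proof}

\section{Boundedness}\label{SBd}

In this section a \emph{constant} is a positive number which does not depend on the threefold.

\begin{Prop}\label{Conic}
Let $X$ be a $\QQ$-factorial threefold of Fano type. Let $\pi\colon X\to S$ be a contraction onto a Du Val del Pezzo surface of Picard rank one. If the conic bundle $\pi$ is not special, then $X$ belongs to a birationally bounded set.
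\end{Prop}
\begin{proof}
Apply Lemma~\ref{FT}(iii) and choose an $N$-complement $\Delta$. A horizontal component of coefficient $1$ is a bisection. It is not birationally ruled, since $\pi$ is not special, so Lemma~\ref{NonUni} applies. We may therefore assume that the horizontal part $\Delta^h$ has coefficients at most $1-\frac1N$.

The divisor $H=-2K_S$ is ample and free, with $H^2\leqslant36$. We claim that the volume of $L=-K_X+7N\pi^*H$ is bounded. Let $\ell$ be the fiber over a general point $s$. Vanishing to order $mM$ along $\ell$ imposes at most $m^3M^2+O(m^2)$ conditions on sections of $mL$. So if $\vol(L)>6M^2$, there is an effective $D\simq L$ with $\mult_\ell D\geqslant M$.

The divisor $\Gamma=(1-\frac1{2N})\Delta+\frac1{2N}D$ is lc on the generic fiber, and $K_X+\Gamma\simq\frac72\pi^*H$. Put $\mu=\mult_\ell\Gamma\geqslant M/2N$. Blow up $\ell$ and $s$, and let $e$ be the exceptional curve. Theorem~\ref{CBF}, applied to the proper transform of $\Gamma$, shows that $4H-\mu e$ is pseudoeffective. Since $H-e$ is nef, we get $\mu\leqslant144$. This proves the claim.

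Let $W\to X$ be a log resolution, and let $\Theta$ be the proper transform of $(1+\frac1N)\Delta^h$. Then $(W,\Theta)$ is klt and $K_W+\Theta$ is big over $S$. On a minimal model over $S$, the divisor $K+\Theta+6\pi^*H$ is nef by the bound on lengths of extremal rays. Therefore $K_W+\Theta+7\pi^*H$ is big. Its volume is at most $\vol(L)/N^3$.

Represent $7\pi^*H$ by half of a general member of $|14\pi^*H|$. The coefficients of the boundary then lie in a fixed finite set. By \cite[Theorem~1.3]{HMX}, a fixed multiple of this log canonical divisor defines a birational map. The image has bounded degree.
\end{proof}

\begin{Prop}\label{Pencil}
Let $X$ be a $\QQ$-factorial threefold of Fano type with a contraction to $\PP^1$. Suppose that the generic fiber $F$ is smooth, and is a del Pezzo surface or a conic bundle of Picard rank two over $\KK$. Assume the following.
\begin{enumerate}
\item[\textup{(H1)}] No surface of Fano type birational to $F$ over $\KK$ has a positive complement which is not klt.
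\item[\textup{(H2)}] No fibration into conics on a surface birational to $F$ over $\KK$ defines a special conic bundle.
\end{enumerate}
Then $X$ belongs to a birationally bounded set.
\end{Prop}
\begin{proof}
Let $\Delta$ be an $N$-complement of $X$, and let $\Delta_0$ be as in \eqref{Delta0}. If $(F,\Delta)$ is klt, then $\frac12(\Delta+\Delta_0)$ restricts to a positive $\frac1{2N}$-lc complement. In that case Proposition~\ref{Model} finishes the proof. So assume that $(F,\Delta)$ is not klt. By (H1), the complement $\Delta|_F$ is not positive.

We use two consequences of the hypotheses.
\begin{enumerate}
\item[($*$)] Let $Y$ be a $\QQ$-factorial model of Fano type, and let $D\simq-K_Y-\varepsilon\Phi$ be effective, with $\varepsilon\geqslant0$. Then $D$ is lc on the generic fiber, and it is klt there if $\varepsilon>0$.
\item[($**$)] Let a crepant model of $(F,\Delta)$ with effective boundary be fibered into conics over $\KK$. Then a horizontal component of $\lfloor\Delta\rfloor$ is a geometrically irreducible bisection of genus one.
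\end{enumerate}
If ($*$) failed, the segment joining $D$ to a boundary as in \eqref{Delta0} would contain a positive complement which is not klt. For ($**$), the component has degree at most $2$ over the base. The corresponding surface is an lc place of $(X,\Delta)$, so it is birational to a surface with a complement. By (H2) it is not birationally ruled, and adjunction leaves only genus one.

\medskip
\emph{Step 1. The pair $(F,\Delta)$ is geometrically bounded.}
The coefficients of $\Delta$ are at least $\frac1N$, so it suffices to bound $F$. We may assume that $F$ is a conic bundle.

If $K_F^2<0$, then some $\KK$-component $C$ of $\Delta$ has $K_F\cdot C>0$. It is horizontal, and it is the only $\KK$-curve of negative self-intersection. Let $c$ be its coefficient. If $c=1$, then ($**$) and adjunction give $\Delta=C$, which contradicts the bigness of $-K_F$. Thus $\frac1N\leqslant c\leqslant1-\frac1N$.

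In particular $C$ has degree at most $2N$ over the base, and so it has at most $2N$ geometric components. From $(K_F+cC)\cdot C\leqslant0$ we obtain
\[
(1-c)C^2\geqslant(K_F+C)\cdot C\geqslant-4N .
\]
Hence $K_F^2=-K_F\cdot\Delta\geqslant-cK_F\cdot C\geqslant C^2\geqslant-4N^2$. This bounds the number of singular fibers.

A geometric section of self-intersection $-e<0$ has coefficient at least $1-\frac2e$ in $\Delta$. This coefficient is less than $1$ by ($**$), so $e\leqslant2N$. Therefore $F$ is geometrically a blow up of $\FF_n$, $n\leqslant2N$, at boundedly many points.

\medskip
\emph{Step 2. The lc curves.}
Repeatedly blow up the zero-dimensional lc centers at which the pair is not geometrically snc. Each such point has multiplicity $>1$, so the exceptional curves have positive coefficients. We obtain a smooth dlt pair $(F_1,\Delta)$ with $\lfloor\Delta\rfloor\neq0$. It is dominated by the minimal log resolution, so it is geometrically bounded.

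Let $E_1,\dots,E_l$ be the $\KK$-components of $\lfloor\Delta\rfloor$ on $F_1$. By Lemma~\ref{Lift}, the residue field of every node of $\sum E_i$ is the function field of an \emph{irrational} curve.

\medskip
\emph{Step 3. A big lc place.}
Extract from $X$ the divisors $\cE_i$ corresponding to the $E_i$, and run the $(-\cE_1)$-MMP over $\PP^1$. We obtain a fibration $X'\to T$ of relative Picard rank one, with $\cE_1$ relatively ample. The generic fiber $F'$ of $X'\to\PP^1$ is a contraction of $F_1$. We show that $\cE_1$ may be assumed big on $X'$.

Suppose that $T=\PP^1$ and $\cE_1$ is not big. Then $\cE_1$ and $\Phi$ span the effective cone. So $-K_{X'}\simq a\cE_1+b\Phi$ with $a\geqslant1$ and $b>0$. This contradicts ($*$) for $D=a\cE_1$.

Suppose that $T$ is a surface. Then ($**$) and adjunction give $\Delta|_{F'}=E_1$. By Lemma~\ref{FT}(iii) we may make all fibers over $\PP^1$ irreducible. Now $\Delta$ has no vertical part, because $\Delta|_{F'}$ is not positive. Hence $\cE_1\simq-K_{X'}$ is big.

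A big prime divisor is mobile. In particular, $E_1$ is nef and big on $F'$.

\medskip
\emph{Step 4. The mobile part.}
Let $Y\to X'$ extract those $\cE_i$ which were contracted. Its generic fiber $F''$ fits into morphisms $F_1\to F''\to F'$. Let $Q$ be the pullback of $\cE_1$ to $Y$, and let $P$ be the mobile part in the divisorial Zariski decomposition of $Q$. Then $P$ is big and $0\leqslant P\leqslant Q$. So $P$ is supported on $\sum\cE_i$. The coefficient of $\cE_1$ in $P$ is $1$. We use the same letters for the restrictions of $P$ and $Q$ to $F''$ and for their pullbacks.

Consider the geometric curves on $F_1$ which are orthogonal to $Q$. They include all curves contracted to $F'$, and their intersection matrix is negative definite. If such a curve $C$ is not a component of $\Delta$, then $K_{F_1}\cdot C\leqslant0$. So it is a $(-1)$- or a $(-2)$-curve, and $\Delta\cdot C\leqslant1$. This has two consequences.

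First, $F_1\to F''$ is an isomorphism near the nodes of $\sum E_i$, and $(F'',\Delta)$ is plt away from them. Second, by Step~2, there are only finitely many possibilities for the intersection matrix of these curves together with the components of $\Delta$. Hence the numbers $E_i\cdot E_j$ and $K_{F''}\cdot E_i$ on $F''$ lie in a fixed finite set. So do the coefficients of $Q$ on $F_1$.

We claim that on $F''$
\begin{equation}\label{Psq}
P^2\geqslant c_1
\end{equation}
for a constant $c_1$. The divisor $P$ is nef on $F''$, so it lies in the compact rational polytope
\[
\Pi=\Big\{R=\sum r_iE_i \;\Big|\; r_1=1,\ 0\leqslant R\leqslant Q,\ R\cdot E_i\geqslant0\ \text{for all } i\Big\}.
\]
There are finitely many such polytopes. So it is enough to show that $R^2>0$ on $\Pi$.

All elements of $\Pi$ are nef. If one of them has square zero, then so does a vertex $R$. This vertex is semiample and defines a fibration into conics. Since $Q\cdot R>0$, some $E_i$ is horizontal. It meets the vertical curve $R$, which is supported in $\lfloor\Delta\rfloor$. By adjunction the geometric components of $E_i$ are rational. This contradicts ($**$) and proves \eqref{Psq}.

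\medskip
\emph{Step 5. A nef divisor.}
By Step~2 and Lemma~\ref{FT}(iv), the stable base locus of $P$ does not contain the closure in $Y$ of any node of $\sum E_i$. Choose an effective $P'\simq P$ on $Y$ whose restriction to $F''$ contains no $E_i$ and passes through no node.

Fix a rational constant $\delta$ such that $\delta P\leqslant\Delta$ and $\delta P\cdot E_i<\frac1N$ for all $i$. We check that $(F'',\Delta+\delta P')$ is lc.
\begin{itemize}
\item Near a node, $P'$ is absent.
\item At any other point of $E_i$, the different of $\Delta-E_i$ has coefficient at most $1-\frac1N$. So inversion of adjunction applies.
\item Away from $\sum E_i$, the boundary agrees with the effective divisor $\Delta-\delta P+\delta P'\simq-K_Y$. This is lc on $F''$ by ($*$).
\end{itemize}

Run the $P$-MMP over $\PP^1$. It consists of flips and does not change $F''$. So we may assume that $P$ is nef over $\PP^1$. The non-lc locus of $(Y,\Delta+\delta P')$ lies in finitely many fibers, and $K_Y+\Delta+\delta P'\simq\delta P$ is nef on it. By the cone theorem for arbitrary pairs \cite[Theorem~1.1]{Fu}, each $P$-negative extremal ray is spanned by a curve $C$ with $\delta P\cdot C\geqslant-6$. This curve is horizontal, so $\Phi\cdot C\geqslant1$. Therefore
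\[
L=\delta P+6\Phi
\]
is nef and big.

\medskip
\emph{Step 6. A birational map of bounded degree.}
By \eqref{Psq} and the inequality $\vol(P-\kappa Q)\geqslant P^2-2\kappa P\cdot Q$, there is a constant $\kappa$ such that $P-\kappa Q$ is big on $F''$. The denominators of $Q$ on $F_1$ are bounded. So $P\cdot C$ is bounded below by a constant for all curves $C$ through a very general point of a very general fiber.

Let $W\to Y$ be a log resolution. By \cite[Theorem~3.1]{EKL}, there is a constant integer $m$ such that $mL$ has Seshadri constant $>4$ at very general points of a very general fiber $\Phi_1\subset W$. By Kawamata--Viehweg vanishing, $|K_{\Phi_1}+\lceil mL\rceil|$ separates two very general points. Put
\[
M=K_W+\lceil mL\rceil+\Phi_1+\Phi_2,
\]
where $\Phi_2$ is another very general fiber. Since $H^1(W,K_W+\lceil mL\rceil)=0$, all sections of $M$ on $\Phi_1\sqcup\Phi_2$ extend to $W$. Hence $|M|$ defines a birational map.

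The pushforward of $M$ to $Y$ is at most $K_Y+(m+1)\Delta+(6m+2)\Phi$. So $\vol(M)\leqslant m^3\vol(-K_Y+8\Phi)$. By ($*$) and Theorem~\ref{CBF}, no multiple of $-K_Y-3\Phi$ is effective. Restricting sections successively to general fibers, and then using the Hodge index theorem, we get
\[
\vol(-K_Y+8\Phi)\leqslant33\vol(-K_{F''})\leqslant33\,\frac{(K_{F''}\cdot Q)^2}{Q^2}.
\]
The right hand side is bounded by Step~4. Thus $X$ is birational to a projective variety of bounded degree.
\end{proof}

\section{Birational classes of Fano type}

\begin{proof}[Proof of Theorem \ref{MainTh}]
By Proposition~\ref{Suff}, it remains to show that the threefolds of Fano type which are neither of type (A) nor of type (B) are birationally bounded. We then let $\mathfrak B$ be the set of these threefolds.

Let $X$ be one of them. By Lemma~\ref{FT}(i) we may assume that it is a Mori fiber space $X\to S$. If $S$ is a point, we apply Theorem~\ref{Birkar}.

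If $S$ is a surface, then it has Du Val singularities \cite[Theorem~1.2.7]{MP}. The $K_S$-MMP ends either with a Du Val del Pezzo surface of Picard rank one or with a fibration over $\PP^1$. In the first case we apply Lemma~\ref{Special} and Proposition~\ref{Conic}.

In all remaining cases $X$ has a contraction to $\PP^1$. After the $K_X$-MMP over $\PP^1$, the generic fiber is a smooth del Pezzo surface or a smooth conic bundle of Picard rank two. Condition (H1) holds by Proposition~\ref{NonKlt}, and (H2) holds by Lemma~\ref{Special}. Proposition~\ref{Pencil} completes the proof.
\end{proof}

For Theorem~\ref{RigTh} we need a variant of the standard computation of log canonical thresholds on del Pezzo surfaces of degree $1$, compare \cite{Ch}.

\begin{Lemma}\label{DP1}
Let $F$ be a smooth del Pezzo surface of degree $1$ and Picard rank one over $\KK$. Let $\Delta$ be a complement which is not klt. Then $\Delta$ is a smooth or nodal member of $|-K_F|$, or $|-K_F|$ has a cuspidal member defined over $\KK$.
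\end{Lemma}
\begin{proof}
If $\lfloor\Delta\rfloor\neq0$, then $\Delta\in|-K_F|$ by degree. Otherwise some geometric point $x$ is an lc center, and $\mult_x\Delta>1$. Let $C$ be an anticanonical curve through $x$. Write $\Delta=cC+(1-c)D$, where $c<1$ and the effective divisor $D$ does not contain $C$.

We have $\mult_xC\cdot\mult_xD\leqslant C\cdot D=1$. So $C$ is singular at $x$, and $(F,2D)$ is lc at $x$. Let $\theta$ be the log canonical threshold of $C$. It equals $1$ for a node and $\frac56$ for a cusp. Since $\Delta$ is not klt at $x$, convexity gives
\[
\frac c\theta+\frac{1-c}2\geqslant1 .
\]
Thus $C$ is cuspidal and $c\geqslant\frac57$. Only one component of $\Delta$ can have coefficient $>\frac12$, so $C$ is defined over $\KK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RigTh}]
Suppose that $E$ exists. In case (i) the complement $E$ is positive by Lemmas~\ref{Uni} and~\ref{Lift}. In case (ii) it is positive by Lemma~\ref{Lift}, applied after blowing up the node. In both cases Proposition~\ref{Model} gives a model of Fano type. In case (iii) the Weierstrass equation of $F\setminus E$ is that of Example~\ref{Exs}(i), and we use Proposition~\ref{Suff}.

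Now suppose that there is no such $E$. Let $\chi\colon X\dashrightarrow X'$ be a birational map to a Mori fiber space. Assume that $X'$ is of Fano type, or that $\chi$ is not an isomorphism of generic fibers over $\PP^1$. By Lemma~\ref{FT}(i), it suffices to show that $X$ then lies in a birationally bounded set.

Every mobile boundary $\QQ$-linearly equivalent to $-K_F$ is canonical. So $F$ is birationally superrigid over $\KK$ by the Noether--Fano inequality. Decompose $\chi$ into Sarkisov links \cite{HM}. As long as the links are defined over $\PP^1$, they are isomorphisms on generic fibers.

The first link which is not defined over $\PP^1$, if there is one, is of type III or IV over a point. By the construction in \cite[Theorem~3.7]{HM}, its source has a big klt boundary with numerically trivial log canonical class. So the source is of Fano type. If there is no such link, then $X'$ is of Fano type. In either case we may replace $X$ by a Mori fiber space of Fano type with generic fiber $F$.

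Let $F$ be divisorially canonical, and let $\Delta$ be an $N$-complement of $X$. If $(F,\Delta)$ is klt, we apply Proposition~\ref{Model} to $\frac12(\Delta+\Delta_0)$. Otherwise the canonical pair $(F,\Delta)$ has a component $E$ of coefficient $1$. Then $\Delta|_F=E\in|-K_F|$, and $E$ is canonical by adjunction. Its closure is not uniruled, so Lemma~\ref{NonUni} applies.

Let $F$ be a del Pezzo surface of degree $1$. Condition (H2) holds by superrigidity. Also, every smooth surface birational to $F$ has a birational morphism to $F$. So if (H1) fails, then $F$ itself has a positive complement which is not klt. By Lemma~\ref{DP1} this complement is a smooth or nodal curve $E\in|-K_F|$. Proposition~\ref{Model} and adjunction show that the link of $(F,E)$ has a positive complement. By Lemma~\ref{Links}, the curve $E$ satisfies (i) or (ii), a contradiction. Hence (H1) holds, and Proposition~\ref{Pencil} applies.
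\end{proof}

\begin{Remark}
At the end of \cite[Section~4]{Kr}, Krylov points out that the known rigidity criterion for del Pezzo fibrations of degree $1$ is hard to check, since it involves all fiberwise models at once. Outside $\mathfrak B_3$, Theorem~\ref{RigTh} gives a criterion involving only the anticanonical pencil of the generic fiber.
\end{Remark}

\begin{Remark}
The sets $\mathfrak B$ and $\mathfrak B_n$ are not explicit, because the boundedness theorems which we use are not. In dimension $\geqslant4$ we have answered Question~\ref{Q} only for the pencils of Theorem~\ref{RigTh}, although Section~\ref{SPos} is valid in every dimension. We do not know whether every rationally connected variety is stably birational to a variety of Fano type.
\end{Remark}

\begin{thebibliography}{BCHM}

\bibitem[Am]{Am} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004).

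\bibitem[BB]{BB} L. Bayle, A. Beauville, \emph{Birational involutions of $\PP^2$}, Asian J. Math. 4 (2000).

\bibitem[B12]{B12} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

\bibitem[B19]{B19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[B21]{B21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[B22]{B22} C. Birkar, \emph{Boundedness of Fano type fibrations}, arXiv:2209.08797.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

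\bibitem[CG]{CG} P. Cascini, Y. Gongyo, \emph{On the anti-canonical ring and varieties of Fano type}, Saitama Math. J. 30 (2013).

\bibitem[Ch]{Ch} I. Cheltsov, \emph{Log canonical thresholds of del Pezzo surfaces}, Geom. Funct. Anal. 18 (2008).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Fu]{Fu} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[HM]{HM} C. Hacon, J. McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013).

\bibitem[HMX]{HMX} C. Hacon, J. McKernan, C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).

\bibitem[HX]{HX} C. Hacon, C. Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).

\bibitem[Ji]{Ji} C. Jiang, \emph{On birational boundedness of Fano fibrations}, arXiv:1509.08722.

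\bibitem[Ko07]{Ko07} J. Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007.

\bibitem[Ko13]{Ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[Ko17]{Ko17} J. Koll\'ar, \emph{Conic bundles that are not birational to numerical Calabi--Yau pairs}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem[Kr]{Kr} I. Krylov, \emph{Rationally connected non-Fano type varieties}, Eur. J. Math. 4 (2018); arXiv:1406.3752.

\bibitem[Lin]{Lin} J. Lin, \emph{Birational unboundedness of $\QQ$-Fano threefolds}, arXiv:math/0011242.

\bibitem[MP]{MP} S. Mori, Yu. Prokhorov, \emph{On $\QQ$-conic bundles}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[Ok]{Ok} T. Okada, \emph{On the birational unboundedness of higher dimensional $\QQ$-Fano varieties}, Math. Ann. 345 (2009).

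\bibitem[Pi]{Pi} H. Pinkham, \emph{Deformations of normal surface singularities with $\CC^*$ action}, Math. Ann. 232 (1978).

\bibitem[PS]{PS} Yu. Prokhorov, V. Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. 18 (2009).

\bibitem[Pu]{Pu} A. Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. 69 (2005).

\end{thebibliography}

\end{document}
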